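\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,a4wide}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CAT}{\mathrm{CAT}(0)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{Remark}{Remark}

\title[Busemann spaces and the Binet-Legendre metric]
{Busemann's spaces of nonpositive curvature\\ and the Binet-Legendre metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $G$-space of nonpositive curvature in the sense of Busemann carries a canonical locally $\CAT$ metric with the same affinely parametrized geodesics. This was known for smooth strongly convex Finsler manifolds, by a theorem of Ivanov and Lytchak. We assume no regularity of any kind. It follows that the fundamental group of a compact nonpositively curved $G$-space is a $\CAT$ group, that a $G$-space of negative curvature is itself locally $\CAT$, and that a nonpositively curved $G$-surface is locally $\CAT$ or locally isometric to a normed plane.

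The new metric is obtained by replacing each tangent norm by its Binet-Legendre scalar product.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{line} in a metric space $(X,d)$ we mean a map $\gamma:\R\to X$ such that $d(\gamma(s),\gamma(t))=c\,|s-t|$ for some constant $c\ge0$. The parametrization is part of the data, and constant maps are allowed. We call $X$ a \emph{straight Busemann space} if it has more than one point and the following hold:
\begin{enumerate}[\ (a)]
\item Closed balls are compact.
\item For all $x,y\in X$ there is exactly one line $\gamma_{xy}$ with $\gamma_{xy}(0)=x$ and $\gamma_{xy}(1)=y$.
\item For any two lines $\gamma,\sigma$, the function $t\mapsto d(\gamma(t),\sigma(t))$ is convex.
\end{enumerate}
These spaces are the universal covers of the \emph{$G$-spaces of nonpositive curvature} introduced by Busemann in 1948, see \cite{Bu48} and \cite[Chapter V]{Bu55}. Cartan-Hadamard manifolds and finite-dimensional strictly convex normed spaces are examples. The axioms provide no differentiable structure, and the second example shows that the tangent norms may have corners.

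Condition (c) is weaker than the $\CAT$ condition, and it is an old problem to decide how much weaker. One form of the problem is to find out which geometries satisfy Busemann's axioms. Another, usually traced to Gromov \cite{Gr}, asks whether a convex metric can be replaced by a $\CAT$ metric without losing its symmetries. Kelly and Straus \cite{KS} showed that the only Hilbert geometry satisfying (c) is the hyperbolic one. Berwald metrics of nonpositive flag curvature satisfy (c) locally, see \cite{KK}. The strongest result known to us is due to Ivanov and Lytchak \cite{IL}: a smooth strongly convex Finsler metric is nonpositively curved in Busemann's sense if and only if it is affinely equivalent to a Riemannian metric of nonpositive curvature. Without smoothness, the results we know of concern the topology and the infinitesimal structure \cite{An1,An2,FG}.

We solve the problem of finding a $\CAT$ metric for all spaces satisfying Busemann's axioms. The method is that of Matveev and Troyanov \cite{MT}. To a norm $F$ on an $n$-dimensional space, with unit ball $\Omega$, they attach the \emph{Binet-Legendre} scalar product $g_F$, whose dual is
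\begin{equation}\label{eq.BL}
g_F^*(\theta,\theta)=\frac{n+2}{\operatorname{Vol}(\Omega)}\int_\Omega\theta(v)^2\,dv .
\end{equation}
It is natural under linear isomorphisms, depends continuously on $F$, and equals $F^2$ when $F$ is Euclidean. No derivative of $F$ enters the definition.

Each point $p$ of a straight Busemann space has a tangent normed space $(T_pX,F_p)$, and there is a homeomorphism $\log_p:X\to T_pX$ sending $x$ to the initial velocity of $\gamma_{px}$ (section \ref{sec.tangent}). We write $g_p=g_{F_p}$ and $|v|_g=\sqrt{g_p(v,v)}$.

\begin{definition}
The \emph{Binet-Legendre distance} of $(X,d)$ is the function
\[
d_g(x,y)=|\log_xy|_g .
\]
\end{definition}

It is not evident from this formula that $d_g$ is symmetric, or that it satisfies the triangle inequality.

\begin{theorem}\label{th.main}
Let $(X,d)$ be a straight Busemann space.
\begin{enumerate}[a)]
\item For every line $\gamma$ and all $s,t\in\R$, there is a linear isometry $T_{\gamma(s)}X\to T_{\gamma(t)}X$ sending $\gamma'(s)$ to $\gamma'(t)$.
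\item The function $d_g$ is a metric, and $(X,d_g)$ is a $\CAT$ space.
\item The metrics $d$ and $d_g$ have the same affinely parametrized geodesics.
\item Every isometry of $d$ is an isometry of $d_g$. The two metrics are bilipschitz equivalent, with a constant depending only on the dimension.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) is Theorem \ref{th.type}, and (b) is the content of Theorems \ref{th.triangle} and \ref{th.cat}. By (a), each line of $d$ is a line of $d_g$. Since geodesic segments in a $\CAT$ space are unique, (c) follows. Part (d) follows from the naturality of \eqref{eq.BL} and John's theorem.
\end{proof}

The theorem has the following consequences for a nonpositively curved $G$-space $M$.
\begin{enumerate}[(1)]
\item $M$ carries a locally $\CAT$ metric with the same affinely parametrized geodesics.
\item If $M$ is compact, then $\pi_1(M)$ is a $\CAT$ group.
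\item If $M$ has negative curvature in Busemann's sense, or if its universal cover is Gromov hyperbolic, then the given metric is already locally $\CAT$.
\item If $\dim M=2$, then $M$ is locally $\CAT$ or locally isometric to a normed plane.
\end{enumerate}
The first two are immediate, since the deck group preserves $d_g$. The last two are proved in section \ref{sec.rigid}.

Section \ref{sec.tangent} constructs the tangent norms. In section \ref{sec.type} we prove (a) with the help of Binet-Legendre invariants, which are described in the appendix. Section \ref{sec.triangle} proves the triangle inequality by a calibration argument. It takes the place of Szab\'o's theorem on Berwald spaces (\cite{Sz}, \cite[\S8]{MT}), which cannot be applied because we have no connection. The curvature bound is obtained in section \ref{sec.cat}.

\section{The tangent norms of a straight Busemann space}\label{sec.tangent}

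From now on $X$ is a straight Busemann space. By axioms (a), (b) and the Arzel\`a-Ascoli theorem, $\gamma_{xy}(t)$ is continuous in $(x,y,t)$. If $d(x,p)+d(p,y)=d(x,y)$, then $p$ lies on $\gamma_{xy}$, since otherwise a detour through $p$ would give a second line. Two lines are called \emph{parallel} if $d(\gamma(t),\sigma(t))$ is bounded on $\R$. By convexity this function is then constant.

Fix $p\in X$ and write $tx=\gamma_{px}(t)$ and $\|x\|=d(p,x)$. The metrics
\[
d_{p,t}(x,y)=\tfrac1t\,d(tx,ty),\qquad t>0,
\]
are nondecreasing in $t$. Let $d_p$ be their limit as $t\downarrow0$. The next statement is essentially due to Andreev \cite{An1,An2}. We include a proof, part of which is used again later.

\begin{proposition}\label{prop.normed}
The space $(X,d_p)$ is a finite-dimensional strictly convex normed space, with origin $p$ and scalar multiplication $(t,x)\mapsto tx$.
\end{proposition}

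\begin{proof}
\emph{Step 1.} We have $d_p\le d$, $d_p(sx,tx)=|s-t|\,\|x\|$, and $d_p(tx,ty)=t\,d_p(x,y)$ for $t>0$. Since $d_p\le d$, for $x,y\ne p$ we have
\begin{equation}\label{eq.antipode}
d_p(x,y)=\|x\|+\|y\|\quad\Longrightarrow\quad y=-sx\ \text{ for some }s>0 .
\end{equation}
If $d_p(x,y)=0$, we apply this to $-x$ and $y$ and get $x=y$. Thus $d_p$ is a metric. It has the same compact balls about $p$ as $d$, hence the same topology, and $d_{p,t}\to d_p$ locally uniformly by Dini's theorem.

\smallskip
\emph{Step 2.} Each $(X,d_{p,t})$ is a straight Busemann space. Fix a sequence $t_i\downarrow0$ and a nonprincipal ultrafilter. Take all pointwise ultralimits of lines of $(X,d_{p,t_i})$ with bounded initial points and speeds, and let $\mathcal L$ be the closure of this family under pointwise convergence. Its members are lines of $d_p$, and the distance between any two of them is convex. The family is invariant under affine reparametrization, contains the radial lines $t\mapsto tv$, and joins any two points.

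Every $\ell\in\mathcal L$ is parallel to a radial line. Indeed, let $c>0$ be its speed and let $v_\pm$ be limit points of $R^{-1}\ell(\pm R)$ as $R\to\infty$. Then $\|v_\pm\|=c$, and convexity gives $d_p(\ell(\pm t),tv_\pm)\le\|\ell(0)\|$ for $t\ge0$. Letting $t\to\infty$ we find $d_p(v_+,v_-)=2c$, so $v_-=-v_+$ by \eqref{eq.antipode}.

Conversely, given $x$ and $v$, take a limit as $R\to\infty$ of members of $\mathcal L$ with $\ell(0)=x$ and $\ell(R)=Rv$. We obtain $\ell_{x,v}\in\mathcal L$ with $\ell_{x,v}(0)=x$ and $v_+=v$. It is the only member of $\mathcal L$ starting at $x$ and parallel to $t\mapsto tv$. Put $\tau_v(x)=\ell_{x,v}(1)$. Parallel lines keep a constant distance, so $\tau_v$ preserves $d_p$. Uniqueness gives
\[
\tau_{sv}\circ\tau_{tv}=\tau_{(s+t)v},\qquad \tau_v(p)=v .
\]
Hence $(X,d_p)$ is homogeneous. By \eqref{eq.antipode} all its lines through $p$ are radial. So it satisfies axiom (b), and $\mathcal L$ is the set of all its lines.

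\smallskip
\emph{Step 3.} The isometry $\tau_v$ moves every point by $\|v\|$, so it sends each line to a parallel line. It therefore commutes with every $\tau_w$. A transitive abelian group of transformations is simply transitive, so $v+w:=\tau_v(w)$ is an abelian group law for which $d_p$ is invariant. The identity $t(v+w)=tv+tw$ holds for integers, hence for rationals, hence for all $t$. Thus $(X,d_p)$ is a normed space. It is finite-dimensional by local compactness and strictly convex by \eqref{eq.antipode}.
\end{proof}

We denote this normed space by $(T_pX,F_p)$, the identity map $X\to T_pX$ by $\log_p$, and its inverse by $\exp_p$. Thus \emph{$\log_p$ is a $1$-Lipschitz homeomorphism}, and $n=\dim T_pX$ does not depend on $p$. We give the disjoint union $TX$ of the tangent spaces the topology of $X\times X$, through $(p,x)\mapsto\log_px$. The \emph{velocity} $\gamma'(t)=\log_{\gamma(t)}\gamma(t+1)$ of a line is then continuous in $(\gamma,t)$.

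\begin{lemma}\label{lem.bundle}
\begin{enumerate}[a)]
\item If $v,w\in T_pX$, then $\frac1t\log_{\exp_p(tv)}\exp_p(tw)\to w-v$ in $TX$ as $t\downarrow0$.
\item If $p_i\to p$, then along a subsequence there are linear isomorphisms $A_i:T_{p_i}X\to T_pX$ such that $F_{p_i}\circ A_i^{-1}\to F_p$ and $A_i\circ\log_{p_i}\to\log_p$ locally uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Identify $X$ with $T_pX$. Let $\ell_t$ be the line of $d_{p,t}$ with $\ell_t(0)=v$ and $\ell_t(1)=w$. The vector in question is $\log_{tv}z_t$, where $z_t=t\,\ell_t(1/t)$ stays bounded. By convexity, $d_{p,t}(\ell_t(R),Rz_t)\le F_p(v)$ for $0\le R\le1/t$. Any limit of the $\ell_t$ is a line of $T_pX$, hence affine. So each limit point $z$ of $z_t$ satisfies $F_p(v+R(w-v-z))\le F_p(v)$ for all $R\ge0$. This forces $z=w-v$.

b) By John's theorem and the Arzel\`a-Ascoli theorem, we may identify $T_{p_i}X$ with $\R^n$ so that, along a subsequence, $F_{p_i}$ converges to a norm $F_\infty$ and $\log_{p_i}\circ\exp_p$ converges locally uniformly to a map $\Lambda:T_pX\to(\R^n,F_\infty)$. This map is odd, norm preserving and surjective. It is $1$-Lipschitz, because $\limsup d_{p_i}\le d_{p,t}$ for every $t>0$. If $\Lambda v=\Lambda w$, then
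\[
F_p(v+w)\ge F_\infty(\Lambda v-\Lambda(-w))=2F_p(v)=2F_p(w),
\]
so $v=w$ by strict convexity.

A ball of radius $R$ has the same $n$-dimensional Hausdorff measure in all $n$-dimensional normed spaces. Now $\Lambda$ does not increase this measure, and it maps each ball about $0$ onto the ball of the same radius. Looking at complements, we see that it preserves the measure of every compact set. It therefore maps every closed ball $B(v,r)$ onto $B(\Lambda v,r)$. Hence $\Lambda$ is an isometry, and it is linear by the Mazur-Ulam theorem. Composing our identifications with $\Lambda^{-1}$ gives the maps $A_i$.
\end{proof}

By part (b), the vector operations, the norm $F$ and the scalar product $g$ are continuous on $TX$. We next record a first variation inequality.

\begin{lemma}\label{lem.first}
Let $\Phi:TX\to\R$ be continuous and a seminorm on each fibre. Let $f:X\to\R$ satisfy $f(z)-f(y)\le\Phi(\log_yz)$ for all $y,z$. Suppose that $u\in T_pX$ and $f(\exp_ptu)=f(p)+t\Phi(u)$ for small $|t|$. Then, for $w\in T_pX$ and $s>0$, every limit point $\delta$ of $\frac1t(f(\exp_ptw)-f(p))$ as $t\downarrow0$ satisfies
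\begin{equation}\label{eq.first}
\Phi(su)-\Phi(su-w)\le\delta\le\Phi(su+w)-\Phi(su).
\end{equation}
In particular, $\delta=d\Phi_u(w)$ if $\Phi|_{T_pX}$ is differentiable at $u$.
\end{lemma}

\begin{proof}
Apply the hypothesis to the pairs $(\exp_p(-stu),\exp_ptw)$ and $(\exp_ptw,\exp_pstu)$, divide by $t$ and use Lemma \ref{lem.bundle}(a). For the last claim let $s\to\infty$.
\end{proof}

We write $Df(w)$ for the limit of these difference quotients when it exists.

\begin{lemma}\label{lem.chart}
Let $f:X\to\R^n$ be locally Lipschitz, with $Df$ defined on all of $TX$. Suppose that $Df$ is continuous at the points of $T_pX$ and restricts to a linear isomorphism on $T_pX$. Then $f$ is a bilipschitz map from a neighborhood of $p$ onto an open set. Such a map exists for every $p$.
\end{lemma}

\begin{proof}
Let $x_j\ne y_j$ tend to $p$. Along a subsequence, the unit velocities of the segments from $x_j$ to $y_j$ converge uniformly to a unit vector $w\in T_pX$. Integration gives $(f(y_j)-f(x_j))/d(x_j,y_j)\to Df(w)\neq0$. So $f$ is bilipschitz near $p$, and it is open there by invariance of domain.

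To construct $f$, choose unit vectors $u_1,\dots,u_n$ at which $F_p$ is differentiable, with linearly independent differentials. Let $f_i$ be the distance from $\exp_p(-u_i)$. It is convex along lines, so $Df_i$ exists. Apply \eqref{eq.first} with $\Phi=F$ at points tending to $p$, and then let $s\to\infty$. This shows that $Df_i(w_j)\to dF_{u_i}(w)$ whenever $w_j\to w\in T_pX$.
\end{proof}

Thus $X$ is a Lipschitz manifold. Null sets are defined on it, and Rademacher's theorem and the area formula can be used in charts.

\section{On the velocity of a line}\label{sec.type}

Two pairs $(N,v)$ and $(N',v')$, each consisting of a norm and a vector, are \emph{isometric} if some linear isometry from $N$ to $N'$ sends $v$ to $v'$.

\begin{theorem}\label{th.type}
For every line $\gamma$, the pairs $(F_{\gamma(t)},\gamma'(t))$, $t\in\R$, are mutually isometric.
\end{theorem}

\begin{Remark}
In the smooth case, Ivanov and Lytchak \cite{IL} deduce such a statement from the convexity of the norms of Jacobi fields, and we borrow this starting point. We have no Jacobi equation, and the norms cannot be differentiated twice. Instead we compare two families of norms which are isometric at almost every time but move in opposite directions.
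\end{Remark}

The comparison uses the \emph{Binet-Legendre invariants} $I(N,v)$ of Proposition \ref{prop.inv}. They determine the pair $(N,v)$ up to isometry. Each of them is a smooth function of $v$ and of finitely many moments $\int f\,e^{-N}$, where $f$ is a polynomial.

\begin{lemma}\label{lem.linear}
Let $P$ and $Q$ be $n$-dimensional vector spaces, let $N_t$, $0<t<1$, be seminorms on $P\oplus Q$, and let $J_0\in Q$, $J_1\in P$. Assume that
\begin{enumerate}[\ (i)]
\item $t\mapsto N_t(J)$ is convex for every $J$;
\item $\ker N_t$ is a complement of $P$ for every $t$, and $\bigcap_t\ker N_t=0$;
\item $J_1-tJ_0\in\ker N_t$ for every $t$.
\end{enumerate}
Then the pairs $(N_t|_P,\,J_1/t)$ are mutually isometric.
\end{lemma}

\begin{proof}
All constants below are locally uniform in time. By (i), we have $|N_b(J)-N_a(J)|\le C|b-a|\,|J|$ for an auxiliary norm $|\cdot|$. Hence the norms $N_t|_P$ are locally uniformly equivalent. Define $S(t):Q\to P$ by $q-S(t)q\in\ker N_t$. This map is locally bounded, and
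\begin{equation}\label{eq.S}
N_b\big((S(b)-S(a))q\big)=N_b\big(q-S(a)q\big).
\end{equation}
The right side is convex in $b$ and vanishes at $b=a$. So $S$ is locally Lipschitz. At its points of differentiability we set
\[
M_t(q)=N_t(S'(t)q).
\]
By convexity, the quantity \eqref{eq.S} is at least $|b-a|\,M_a(q)$. Thus, for $h$ of either sign,
\[
M_a(q)\le\int_0^1N_{a+h}\big(S'(a+\theta h)q\big)\,d\theta .
\]
Multiply by a test function $\chi(a)\ge0$, integrate, and substitute $t=a+\theta h$:
\[
\int\chi(t)\,N_t(S'(t)q)\,dt\le\int_0^1\!\!\int\chi(t-\theta h)\,N_{t+(1-\theta)h}(S'(t)q)\,dt\,d\theta .
\]
Subtract the left side, divide by $|h|$ and let $h\to0^\pm$. Dominated convergence gives, in the sense of distributions,
\begin{equation}\label{eq.opposite}
-(\partial_t^+N_t)(S'(t)q)\ \le\ \frac{d}{dt}M_t(q)\ \le\ -(\partial_t^-N_t)(S'(t)q),
\end{equation}
where $\partial_t^\pm$ denote the one-sided derivatives at a fixed vector.

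In particular $|\frac d{dt}M_t(q)|\le CM_t(q)$. So $M_t(q)$ has a locally Lipschitz representative, which is either everywhere positive or identically zero. In the second case $S(t)q$ is constant, and $q=0$ by (ii). The representatives therefore form a locally Lipschitz family of norms $M_t$ on $Q$, and for almost every $t$ the map
\[
S'(t):(Q,M_t)\to(P,N_t)
\]
is a linear isometry. For each $p\in P$, we have $\partial_t^+N_t(p)=\partial_t^-N_t(p)$ except for countably many $t$. By Fubini's theorem and \eqref{eq.opposite}, for almost every $t$,
\begin{equation}\label{eq.opp2}
\partial_tM_t=-(\partial_tN_t)\circ S'(t)\qquad\text{almost everywhere on }Q .
\end{equation}
Put $u_t=J_1/t$ and $v_t=-tJ_0$. By (iii), $S(t)J_0=J_1/t$, and hence
\begin{equation}\label{eq.opp3}
S'(t)v_t=u_t,\qquad S'(t)\dot v_t=-\dot u_t .
\end{equation}

Let $I$ be a Binet-Legendre invariant. The locally Lipschitz functions $I(N_t|_P,u_t)$ and $I(M_t,v_t)$ agree almost everywhere, hence everywhere. Fix a time $t_0$ at which the above statements hold, and identify $Q$ with $P$ by the fixed map $S'(t_0)$. The two families of pairs then coincide at $t_0$. By \eqref{eq.opp2}, \eqref{eq.opp3} and dominated convergence, their moments and their vectors have opposite derivatives at $t_0$. By the chain rule, the derivative of $I(N_t|_P,u_t)$ at $t_0$ equals its own negative. So this function is constant, and Proposition \ref{prop.inv} completes the proof.
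\end{proof}

\begin{proof}[Proof of Theorem \ref{th.type}]
The invariants $I$ are continuous on $TX$ by Lemma \ref{lem.bundle}(b). It is therefore enough to treat the lines $\gamma_{xy}$ for a dense set of pairs $(x,y)$, and only the times $0<t<1$.

\smallskip
\emph{Step 1: choice of the line.} Identify the space $\mathcal G$ of lines with $X\times X$ by $\gamma\mapsto(\gamma(-1),\gamma(2))$, and work in bilipschitz charts of $\mathcal G$ with values in $\R^{2n}$. By convexity, the maps $e_t(\gamma)=\gamma(t)$, $-1\le t\le2$, are uniformly Lipschitz. Kirchheim's theorem \cite[Theorem 2]{Ki} states that a Lipschitz map $e$ from a Euclidean domain to a metric space has at almost every point $a$ a seminorm $N$ with
\[
d(e(b),e(c))=N(b-c)+o(|b-a|+|c-a|).
\]
Let $Z\subset\mathcal G$ be the set where this fails for some $e_t$ with rational $t$, or where the Lipschitz bijection $\rho=(e_0,e_1):\mathcal G\to X\times X$ does not have an invertible differential. By the area formula, $\rho(Z)$ is a null set.

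For almost every $x$, we thus have $(x,y)\notin\rho(Z)$ for almost every $y$. The map $\log_x$ is Lipschitz and open, so its differential is invertible on a subset of positive measure of every nonempty open set. Hence there is a dense set of pairs $(x,y)\notin\rho(Z)$, $x\neq y$, such that
\begin{equation}\label{eq.nondeg}
F_x(\log_xy'-\log_xy)\ge c\,d(y,y')
\end{equation}
for some $c>0$ and all $y'$ near $y$. Fix such a pair and put $\gamma=\gamma_{xy}$.

\smallskip
\emph{Step 2: the seminorms.} For $J,J'\in\R^{2n}$ and small $s>0$, the functions
\[
t\mapsto\tfrac1s\,d\big(e_t(\gamma+sJ),e_t(\gamma+sJ')\big)
\]
are convex and uniformly bounded on $[-1,2]$. As $s\downarrow0$ they converge for rational $t$, hence for all $t\in(-1,2)$. The limit has the form $N_t(J-J')$, where $N_t$ is a seminorm and $N_t(J)$ is convex in $t$. Since $d\rho$ is invertible at $\gamma$, the sum $N_0+N_1$ is a norm.

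The curves $s\mapsto\gamma(\,\cdot+s)$ and $s\mapsto\gamma((1+s)\,\cdot\,)$ in $\mathcal G$ are Lipschitz. Choose $s_k\downarrow0$ along which their difference quotients in the chart converge to vectors $J_0$ and $J_1$. For fixed $t$, the uniformly Lipschitz maps $J\mapsto s_k^{-1}\log_{\gamma(t)}e_t(\gamma+s_kJ)$ subconverge to a map $E_t:\R^{2n}\to T_{\gamma(t)}X$ with $E_t(0)=0$ and
\[
F(E_tJ-E_tJ')=N_t(J-J'),\qquad E_tJ_0=\gamma'(t),\qquad E_tJ_1=t\gamma'(t).
\]
As $F$ is strictly convex, $E_t$ preserves midpoints and is therefore linear. In particular $\dim\ker N_t\ge n$. Since $N_0+N_1$ is a norm, $P=\ker N_0$ has dimension exactly $n$. It contains $J_1$ and does not contain $J_0$. Let $Q$ be a complement of $P$ containing $J_0$.

\smallskip
\emph{Step 3: nondegeneracy.} Let $J\in P$ and $y_s=e_1(\gamma+sJ)$. The lines $\gamma+sJ$ and $\gamma_{xy_s}$ are $o(s)$-close at time $0$ and agree at time $1$, so they are $o(s)$-close on $[0,1]$. For $0<t<1$, \eqref{eq.nondeg} gives
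\[
d(\gamma_{xy_s}(t),\gamma(t))\ge t\,F_x(\log_xy_s-\log_xy)\ge ct\,d(y_s,y).
\]
Hence $N_t\ge ct\,N_1$ on $P$. So $\ker N_t$ is a complement of $P$, and $E_t$ is an isometry from $(N_t|_P,J_1/t)$ onto $(F_{\gamma(t)},\gamma'(t))$. A vector lying in $\ker N_t$ for all $0<t<1$ lies in $\ker N_0\cap\ker N_1=0$ by continuity. All hypotheses of Lemma \ref{lem.linear} are now verified.
\end{proof}

\section{The triangle inequality}\label{sec.triangle}

By Theorem \ref{th.type}, all tangent spaces are isometric to a single strictly convex normed space $(\R^n,N)$. Its group $\Gamma$ of linear isometries is compact and preserves $g=g_N$. Each vector of $TX$ determines a $\Gamma$-orbit in $\R^n$, which we call its \emph{type}. All velocities of a line have the same type, which we call the type of the line.

A continuous $\Gamma$-invariant function $\Phi$ on $\R^n$ defines a function on $TX$, denoted by the same letter, and this function is continuous by Lemma \ref{lem.bundle}(b). If $\Phi$ is a seminorm, we put $d_\Phi(x,y)=\Phi(\log_xy)$. Then for every line
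\[
d_\Phi(\gamma(s),\gamma(t))=|s-t|\,\Phi(\gamma'(0)).
\]
In particular $d_\Phi$ is symmetric. We call $\Phi$ \emph{admissible} if $d_\Phi$ satisfies the triangle inequality. For instance, $N$ is admissible, because $d_N=d$.

\begin{theorem}\label{th.triangle}
The Binet-Legendre norm $|\cdot|_g$ is admissible, so $d_g$ is a metric.
\end{theorem}

We shall build calibrations for $d_g$ from Busemann functions. Part (a) of the next lemma is modelled on the theory of rank rigidity, where first integrals of the geodesic flow are constant on asymptote classes \cite{BBS}.

\begin{lemma}\label{lem.busemann}
Let $c$ be a nonconstant line.
\begin{enumerate}[a)]
\item For each $y\in X$ there is a unique line $c_y$ with $c_y(0)=y$ such that $d(c_y(t),c(t))$ is bounded for $t\le0$. The field $u(y)=c_y'(0)$ is continuous, and all its values have the type of $c$.
\item Let $\Phi$ be admissible and differentiable at the vectors of this type. Then there is a Lipschitz function $b:X\to\R$ with $Db(w)=d\Phi_{u(y)}(w)$ for all $y\in X$ and $w\in T_yX$. If $\Phi=N$, then $b$ is convex along lines.
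\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $\sigma_s$ be the line with $\sigma_s(-s)=c(-s)$ and $\sigma_s(0)=y$. By convexity, $d(\sigma_s(t),c(t))\le d(y,c(0))$ on $[-s,0]$. So any limit of $\sigma_s$ as $s\to\infty$ has the required property, with the same bound. Convexity also gives uniqueness, and continuity follows from uniqueness and this bound. Since $\log_{c(-s)}$ is $1$-Lipschitz,
\[
F\big(\sigma_s'(-s)-c'(-s)\big)\le d(y,c(0))/s .
\]
Thus the type of $\sigma_s$ tends to the type of $c$.

b) The functions $d_\Phi(c(-s),\cdot)-d_\Phi(c(-s),c(0))$ are uniformly Lipschitz. Let $b$ be a limit along a sequence $s\to\infty$. Then $b(z)-b(y)\le d_\Phi(y,z)$ for all $y,z$. Evaluating along $\sigma_s$, we find $b(c_y(t))=b(y)+t\Phi(u(y))$. Now apply Lemma \ref{lem.first}. If $\Phi=N$, then $b$ is a limit of convex functions.
\end{proof}

If $N$ is differentiable at the unit vector $a$, we define a $\Gamma$-invariant seminorm by
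\[
\Phi_a(w)=\max_{R\in\Gamma}\,dN_a(Rw).
\]

\begin{lemma}\label{lem.admissible}
Each seminorm $\Phi_a$ is admissible.
\end{lemma}

\begin{proof}
For $w\in T_yX$, the number $\Phi_a(w)$ is the maximum of $dF_u(w)$ over the vectors $u\in T_yX$ of type $\Gamma a$. Given $x,y\in X$, choose $u\in T_xX$ realizing this maximum for $w=\log_xy$. Let $b$ be the convex function attached by Lemma \ref{lem.busemann} to $N$ and the line $c(t)=\exp_x(tu)$. Convexity gives
\[
b(y)-b(x)\ge Db(\log_xy)=d_{\Phi_a}(x,y).
\]
On the other hand $Db\le\Phi_a$ on all of $TX$. Integrating along lines, we get for every $z\in X$
\[
b(y)-b(x)=\big(b(z)-b(x)\big)+\big(b(y)-b(z)\big)\le d_{\Phi_a}(x,z)+d_{\Phi_a}(z,y).\qedhere
\]
\end{proof}

If $N$ is differentiable away from $0$, then $|\cdot|_g$ is a supremum of multiples of the $\Phi_a$, and Theorem \ref{th.triangle} follows at once. To allow corners, we need linear combinations with coefficients of both signs. Fix a dense sequence $a_j$ of differentiability points in the unit sphere of $N$, and put $\Phi_j=\Phi_{a_j}$.

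\begin{lemma}\label{lem.span}
For a dense set of vectors $v\in\R^n$, all $\Phi_j$ are differentiable at $v$, and $g(v,\cdot)$ is a finite linear combination of the covectors $d(\Phi_j)_v$.
\end{lemma}

\begin{proof}
The functions $\Phi_j$ separate the orbits of $\Gamma$. Indeed, suppose that $\Phi_j(v)=\Phi_j(w)$ for all $j$. Since $N=\sup_j\Phi_j$, we may assume that $N(v)=N(w)=1$. Choose a subsequence with $a_j\to v$ such that $dN_{a_j}$ converges to a functional $\alpha$. This functional supports the unit ball at $v$, and $\max_R\alpha(Rw)=\max_R\alpha(Rv)=1$. By strict convexity, $Rw=v$ for some $R\in\Gamma$.

The principal orbits fill an open dense subset of $\R^n$. Their orbit space is a smooth manifold, of dimension $r$ say, and the projection onto it is a submersion. On any small closed coordinate cube $K$ of this manifold, the functions $2^{-j}\Phi_j$ define an injective Lipschitz map $H:K\to\ell^2$. It is differentiable wherever all its components are, hence almost everywhere. The set $H(K)$ has topological dimension $r$, so its $r$-dimensional Hausdorff measure is positive by Szpilrajn's theorem \cite[Chapter VII]{HW}. By the area formula \cite{Ki}, $dH$ has rank $r$ at some interior point of $K$.

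At a vector $v$ over such a point, the covectors $d(\Phi_j)_v$ span the annihilator of $T_v(\Gamma v)$. This annihilator contains $g(v,\cdot)$, because $\Gamma$ preserves $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.triangle}]
Let $x,y,z\in X$. Since $\log_x$ is a homeomorphism and $d_g$ is continuous, we may assume that $c=\gamma_{xy}$ has the type of a vector $v\neq0$ as in Lemma \ref{lem.span}. Write $g(v,\cdot)=\sum\lambda_j\,d(\Phi_j)_v$. Let $b_j$ be the function attached by Lemma \ref{lem.busemann} to $c$ and $\Phi_j$, and put $b=\sum\lambda_jb_j$.

The field $u$ is the same for all $j$ and has the type of $v$ at every point. Hence $Db=g(u,\cdot)$ and $|u|_g=|v|_g$ everywhere. Along $c$ we have $u=c'$. Integrating along the three sides of the triangle, we obtain
\[
|v|_g\,d_g(x,y)=b(y)-b(x)\le|v|_g\big(d_g(x,z)+d_g(z,y)\big).\qedhere
\]
\end{proof}

\section{The curvature of the Binet-Legendre distance}\label{sec.cat}

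\begin{theorem}\label{th.cat}
Every map $\log_x:(X,d_g)\to(T_xX,g_x)$ is $1$-Lipschitz, and $(X,d_g)$ is a $\CAT$ space.
\end{theorem}

We know that $\log_x$ is $1$-Lipschitz for $d$ and $F$. This alone is not enough, because a linear contraction between two norms need not contract their Binet-Legendre products. We shall show that the adjoint of the differential of $\log_x$ is a contraction as well.

\begin{proof}
Put $E=\frac12d_g^2$. By Theorem \ref{th.triangle}, Lemma \ref{lem.first} applies to $f=d_g(x,\cdot)$ and $\Phi=|\cdot|_g$. It gives
\begin{equation}\label{eq.gauss}
D\big(E(x,\cdot)\big)(w)=-g_y(\log_yx,w),\qquad w\in T_yX,
\end{equation}
for $y\ne x$, and the formula is trivial for $y=x$. The right side is linear in $w$ and continuous in all variables.

By Lemma \ref{lem.chart}, the map $\varphi=(E(q_1,\cdot),\dots,E(q_n,\cdot))$ is a bilipschitz chart near $p$ whenever the vectors $\log_pq_i$ form a basis. (Distance coordinates on $G$-spaces were used in a similar way by Berestovskii \cite{Be}.) Integrating \eqref{eq.gauss} along short segments, we see that $h=E(x,\cdot)$ satisfies
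\[
h(z)-h(y)=Dh(\log_yz)+o(d(y,z))\qquad\text{as }z\to y,
\]
and so does $\varphi$. Hence $h\circ\varphi^{-1}$ is differentiable, with the continuous differential $Dh\circ(D\varphi)^{-1}$. These charts therefore make $X$ a $C^1$ manifold with tangent bundle $TX$. On it $g$ is a continuous Riemannian metric, lines are $C^1$ curves with velocity $\gamma'$, and $E$ is a $C^1$ function on $X\times X$.

For almost every $(x,y)$, the differentials
\[
L=d_y\log_x:T_yX\to T_xX,\qquad L'=d_x\log_y:T_xX\to T_yX
\]
exist, and neither increases the norm $F$. By \eqref{eq.gauss} and the symmetry of $E$, in a product chart $\partial_xE$ is locally Lipschitz in $y$, locally uniformly in $x$. The same holds with $x$ and $y$ exchanged. So the distribution $\partial_x\partial_yE$ is represented by each of the two pointwise mixed derivatives, and these agree almost everywhere:
\[
g_x(Lw,v)=g_y(w,L'v),\qquad v\in T_xX,\ w\in T_yX .
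\]
Thus $L'$ is the $g$-adjoint of $L$. The operator $L'L$ does not increase $F_y$, so its eigenvalues are at most $1$. Its largest eigenvalue is the square of the $g$-norm of $L$. Therefore
\[
|Lw|_g\le|w|_g .
\]
For almost every $x$, this bound holds at almost every $y$. Since $g$ is continuous, mollification in charts shows that $\log_x$ does not increase the $g$-length of any $C^1$ curve. The $g$-length of $\gamma_{yz}|_{[0,1]}$ is $d_g(y,z)$, so
\[
|\log_xy-\log_xz|_g\le d_g(y,z).
\]
By continuity this holds for every $x$.

The last step is classical, compare \cite[Chapter XI]{La}. Let $x,y,z\in X$ and $m=\gamma_{yz}(\frac12)$. Put $\xi=\log_mx$ and $\eta=\log_my=-\log_mz$. Then
\[
d_g(x,y)^2+d_g(x,z)^2\ge|\xi-\eta|_g^2+|\xi+\eta|_g^2=2\,d_g(x,m)^2+\tfrac12\,d_g(y,z)^2 .
\]
This is the Bruhat-Tits inequality, which characterizes $\CAT$ spaces among geodesic spaces \cite[II.1.9]{BH}.
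\end{proof}

\section{On Busemann spaces which are not $\CAT$}\label{sec.rigid}

If the tangent norm $N$ is Euclidean, then $d=d_g$ and $(X,d)$ is $\CAT$. Otherwise the geometry of $X$ is strongly restricted.

\begin{theorem}\label{th.rigid}
Let $(X,d)$ be a straight Busemann space which is not $\CAT$.
\begin{enumerate}[a)]
\item Every nonconstant line bounds a convex subset isometric to a normed half-plane.
\item If the isometry group $\Gamma$ of the tangent norm is finite, then $X$ is a normed space. This is always the case when $n=2$.
\end{enumerate}
\end{theorem}

\begin{proof}
a) We first work in the $\CAT$ metric $d_g$. By Lemma \ref{lem.bundle}(a), its angles are the $g$-angles between velocities. Let $\gamma$ be a line of unit speed. Since $N$ is not Euclidean, the unit sphere of $g$ contains an orbit $\mathcal O$ different from the type of $\gamma$. Let $\theta$ be the angular distance between these two orbits. As $-\mathrm{id}\in\Gamma$, we have $0<\theta\le\pi/2$.

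Fix $s$, and take a ray of type $\mathcal O$ issuing from $\gamma(s)$ at angle $\theta$ with $\gamma'(s)$. For $t<s$, the asymptotic ray from $\gamma(t)$ also has type $\mathcal O$, by Lemma \ref{lem.busemann}(a). It therefore makes an angle at least $\theta$ with $\gamma'(t)$. So the two finite angles of the resulting ideal triangle add up to at least $\pi$. By \cite[II.9.3]{BH}, such a sum is at most $\pi$, with equality only if the triangle spans a flat half-strip. Letting $t\to-\infty$, we obtain a flat sector of angle $\pi-\theta$ with side $\gamma((-\infty,s])$. Letting $s\to\infty$ along a subsequence, we obtain a flat half-plane bounded by $\gamma$.

By Lemma \ref{lem.busemann}(a) again, parallel segments of equal length in this half-plane have the same type. So $d$ is induced there by a norm.

b) Let $c$ be a nonconstant line. Let $u^-$ be the field of Lemma \ref{lem.busemann}, and let $u^+$ be the analogous field of lines asymptotic to $c$ as $t\to+\infty$. Both fields are continuous and take their values in the same finite orbit. The set where they agree is thus open and closed, and it contains $c(0)$. Hence $u^+=u^-$, and a line parallel to $c$ passes through every point. We can now define the isometries $\tau_v$ as in the proof of Proposition \ref{prop.normed}, and Step 3 of that proof shows that $(X,d)$ is a normed space. Finally, a non-Euclidean norm on the plane has a finite isometry group.
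\end{proof}

A normed half-plane is not Gromov hyperbolic. It also contains arbitrarily small nondegenerate triangles in which the midpoints of two sides are at exactly half the length of the third side, which Busemann's definition of negative curvature forbids. This proves consequences (3) and (4) of the introduction.

\begin{Remark}
\textbf{(A)} Unique prolongation of geodesics is needed in Theorem \ref{th.main}. Glue five quadrants of the $\ell^p$ plane cyclically around a vertex, where $1<p<\infty$ and $p\neq2$. The metric is convex \cite{HHP} and all geodesics extend. But the Binet-Legendre speed jumps on a geodesic that reaches the vertex along an edge and leaves along a diagonal. Whether convex spaces with branching geodesics admit some invariant $\CAT$ metric is not decided here.

\textbf{(B)} Our argument uses complete lines in section \ref{sec.triangle}. Unlike the smooth theorem of \cite{IL}, it does not apply to incomplete spaces.
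\end{Remark}

\appendix
\section{Binet-Legendre invariants of a norm and a vector}

Let $N$ be a norm on $\R^n$ with unit ball $\Omega$. For a polynomial $f$, put $m_f(N)=\int f\,e^{-N}$. If $f$ is homogeneous of degree $k$, then $m_f(N)=(n+k)!\int_\Omega f$. Formula \eqref{eq.BL} thus reads
\[
g_N^*(\theta,\theta)=\frac{m_{\theta^2}(N)}{(n+1)\,m_1(N)} .
\]
We use $g_N$ to reduce the linear group to the orthogonal group, as is done for other invariants in \cite[\S10]{MT}. Higher moments in this normalization also appear in the work of Lu and Yang \cite{LY} on Banach's isometric problem.\begin{proposition}\label{prop.inv}
There is a family of functions $I(N,v)$ with the following properties.
\begin{enumerate}[(a)]
\item Each $I$ is a smooth function of $v$ and of finitely many moments $m_f(N)$, defined on the open set where $m_1>0$ and the second moments are positive definite.
\item Two pairs $(N,v)$ and $(N',v')$ are isometric if and only if $I(N,v)=I(N',v')$ for all $I$.
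\end{enumerate}
\end{proposition}

\begin{proof}
Let $A$ be the positive square root of the matrix of $g_N$. It depends smoothly on the moments of degree at most $2$. For $k\ge2$, let $\mu_k(N,v)$ consist of the vector $Av$ and of the linear functional $f\mapsto m_{f\circ A}(N)/m_1(N)$ on polynomials of degree at most $k$. It lies in a finite-dimensional representation of $O(n)$. We take for $I$ all the functions $\Pi\circ\mu_k$, where $\Pi$ is an $O(n)$-invariant polynomial. Property (a) is clear.

By the naturality of $g_N$, the values of $\mu_k$ on isometric pairs lie in one $O(n)$-orbit, so isometric pairs have the same invariants. Conversely, suppose that all invariants of two pairs agree. Invariant polynomials separate the orbits of a compact group, so the sets
\[
\{R\in O(n):\ R\cdot\mu_k(N,v)=\mu_k(N',v')\}
\]
are nonempty. They are compact and nested, and therefore have a common element $R$. Then $RAv=A'v'$, and the uniform probability measures on $RA\Omega$ and $A'\Omega'$ have the same moments. By the Weierstrass theorem these two bodies coincide.
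\end{proof}

\end{document}
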